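# An ultrafilter of character ℵ₁ in a model without P-points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is consistent that there are no P-points while some ultrafilter is generated by ℵ₁ < 𝔠 sets. Hence the existence of an ultrafilter that is not Tukey top does not imply the existence of a P-point. The ultrafilter is also discrete in the sense of Baumgartner.

## 1. Introduction

Ultrafilters are nonprincipal and on ω. An ultrafilter is a *P-point* if each of its countable subfamilies has a pseudo-intersection in it. It is *Tukey top* if, ordered by ⊇, it is Tukey equivalent to $[\mathfrak c]^{<\omega}$. The least size of a base of an ultrafilter is denoted 𝔲.

Benhamou, Dobrinen and Özalp [3] proved that an ultrafilter fails to be Tukey above $\omega^\omega$ exactly when it is a strong P-point. So a very small cofinal type forces an ultrafilter to be a P-point. Conversely, P-points are never Tukey top [9]. Isbell's problem, whether ZFC gives a non-top ultrafilter, was answered negatively by Cancino-Manríquez and Zapletal [6]. This leaves a basic question: can ultrafilters of small cofinal type exist when there are no P-points at all?

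The best previous results are as follows.

* P-points exist if 𝔡 = 𝔠 or 𝔲 < 𝔡 (Ketonen [10]). They also exist under ◇(𝔯), a guessing principle that implies 𝔲 = ℵ₁ (Moore, Hrušák and Džamonja [11]).
* There may be no P-points (Shelah [13, Ch. VI]). There are none in the Silver models (Chodounský and Guzmán [7]). The forcings in these constructions add splitting reals and give 𝔲 = 𝔠. Whether the Silver models contain a non-top ultrafilter is open [8].
* The nonexistence of P-points is consistent with the existence of nowhere dense ultrafilters (Shelah; see the introduction of [12]). It is also consistent with the existence of P-measures [5].

An ultrafilter is *discrete* [2] if every $f:\omega\to\mathbb R$ maps one of its members onto a discrete set. P-points are discrete, and discrete ultrafilters are nowhere dense. To my knowledge, no model without P-points was known to satisfy 𝔲 < 𝔠, to contain a non-top ultrafilter, or to contain a discrete ultrafilter. We obtain all three.

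**Main Theorem.** *Assume CH and $\diamondsuit(\{\alpha<\omega_2:\operatorname{cf}\alpha=\omega_1\})$. There are an ultrafilter $\mathcal U$ and a proper, $\omega^\omega$-bounding, ℵ₂-c.c. forcing $P$ which forces the following.*

1. *There are no P-points, and 𝔠 = ℵ₂.*
2. *$\mathcal U$ generates an ultrafilter. In particular 𝔲 = 𝔡 = ℵ₁.*
3. *For every $f:\omega\to2^\omega$ there is $Y\in\mathcal U$ such that $f[Y]$ is discrete and has countable closure.*

**Corollary.** *If ZFC is consistent, then the following statements, even taken together, do not imply that a P-point exists: 𝔲 = ℵ₁ < 𝔠; there is a non-Tukey-top ultrafilter; there is a discrete ultrafilter.*

*Proof.* The hypotheses of the theorem hold in $L$. Cofinality is a Tukey invariant, so an ultrafilter with a base of size less than 𝔠 is not top. Every countable set of reals embeds in $2^\omega$, so (3) gives discreteness. ∎

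Thus Ketonen's hypothesis 𝔲 < 𝔡 cannot be relaxed to 𝔲 ≤ 𝔡 or to 𝔲 < 𝔠, and ◇(𝔯) cannot be replaced by 𝔲 = ℵ₁.

**Method.** The usual way to keep 𝔲 small in a countable support iteration is to preserve a P-point, which we cannot do. Instead, we show that the names in a countable model can be controlled by any suitable selective *filter* that is far from the P-points destroyed in that model (§4). We then build $\mathcal U$ from ℵ₁ selective filters, arranged so that each P-point is far from all but countably many of them (§5). Every name can therefore be controlled by one of these filters (§6).

Several ingredients are borrowed. The iterands are a version of the tree forcings in Shelah's model with a unique P-point [13, XVIII §4]. The use of dense subsets of $P\cap N$ that lie outside $N$ comes from his notion of strong properness [13, Ch. IX]. The limit step in §4 adapts the Blass–Shelah argument for preserving P-points [4].

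## 2. Selective filters

"Bounding" means $\omega^\omega$-bounding. A *control function* is a strictly increasing $\varphi:\omega\to\omega$ with $\varphi(n)>n$ for all $n$. A set $Z$ is *$\varphi$-sparse* if $\varphi(i)<j$ whenever $i<j$ are in $Z$.

A proper filter $\mathcal F$ containing the cofinite sets is *selective* if:

* every countable subfamily of $\mathcal F$ has a pseudo-intersection in $\mathcal F$;
* $\mathcal F$ contains a $\varphi$-sparse set for every $\varphi$.

In a proper bounding extension, $\mathcal F$ generates a selective filter. This is because countable sets of old objects are covered by old countable sets, and new functions are bounded by old ones. We denote the generated filter by the same letter.

**Lemma 1.** *If $\mathcal F$ is selective and $Z^k\in\mathcal F$ for $k<\omega$, then some $Z\in\mathcal F$ satisfies $Z\setminus k\subseteq Z^k$ for infinitely many $k$.*

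*Proof.* Take $Z'\in\mathcal F$ and $\varphi$ with $Z'\setminus\varphi(i)\subseteq Z^{i+1}$ for all $i$. Let $Z\subseteq Z'$ be a $\varphi$-sparse member of $\mathcal F$. Then $k=i+1$ works for every $i\in Z$. ∎

Numbers $i,b$ are *$\varphi$-close* if $i\le\varphi(b)$ and $b\le\varphi(i)$. Each number is $\varphi$-close to only finitely many numbers. Let $[Z]_\varphi$ be the set of numbers $\varphi$-close to some member of $Z$. We will use the following observation.

(†) If $Z,Z'$ are disjoint subsets of a $\varphi\circ\varphi$-sparse set, then $[Z]_\varphi\cap[Z']_\varphi=\emptyset$.

An ultrafilter $W$ is **far from** $\mathcal F$ if for every control function $\varphi$ there is $Z\in\mathcal F$ with $[Z]_\varphi\notin W$.

A set is *null* for a filter if its complement is in the filter, and *positive* otherwise.

**Lemma 2 (CH).** *There is a selective filter $\mathcal H$ such that every decreasing ω-sequence of positive sets has a positive pseudo-intersection, and every positive set has ℵ₁ pairwise almost disjoint positive subsets.*

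*Proof.* Enumerate the control functions as $\varphi_\xi$ and the decreasing sequences of subsets of ω as $(B^\xi_n)_n$, for $\xi<\omega_1$. We build a $\subseteq^*$-decreasing sequence of sets $H_\xi$ and an increasing sequence of countable families $\mathcal K_\xi$. Every member of $\mathcal K_\xi$ will have infinite intersection with $H_\xi$.

At stage $\xi$, choose a decreasing sequence $(H'_n)_n$ of finite intersections of earlier sets $H_\eta$, such that each earlier $H_\eta$ contains some $H'_n$. At stage 0 put $H'_n=\omega$. Start with the family $\{\omega\}\cup\bigcup_{\eta<\xi}\mathcal K_\eta$. If all the sets $B_n^\xi\cap H'_n$ are infinite, add two disjoint infinite pseudo-intersections of them. Call the result $\mathcal K_\xi$.

Every member of $\mathcal K_\xi$ has infinite intersection with every $H'_n$. Picking the $n$-th point from $H'_n$, we can therefore choose a $\varphi_\xi$-sparse set $H_\xi$ that has infinite intersection with every member of $\mathcal K_\xi$.

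Let $\mathcal H=\{Z:\exists\xi\ H_\xi\subseteq^*Z\}$. This filter is selective, and all members of the families $\mathcal K_\xi$ are positive. So every decreasing sequence of positive sets has two disjoint positive pseudo-intersections. In particular, every positive set splits into two positive sets. Splitting repeatedly along $2^{<\omega}$ and taking pseudo-intersections along the branches gives the almost disjoint family. ∎

Fix such an $\mathcal H$. From now on, "positive" and "null" refer to $\mathcal H$.

## 3. The forcing

A *tree* in this section is a nonempty set of finite sequences $s$, with $s(i)\in2^i$ for all $i<|s|$, that is closed under initial segments and has no maximal node. Let $L_k(T)$ be the set of $i\ge k$ with the following property:

> for every $s\in T$ of length $i$ and every $\sigma\in2^k$, there is $\tau\in2^i$ extending $\sigma$ with $s^\frown\tau\in T$.

For a P-point $W$, let
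$$Q(W)=\{T: L_k(T)\in W\text{ for all }k\},$$
ordered by inclusion.

If $T$ is a condition and $s\in T$, then the tree $T_s$ of nodes comparable with $s$ is a condition. Suppose that we choose $T^s\le T_s$ for each $s\in T$ of length $m$. Then $\bigcup_sT^s$ is a condition with the same nodes of length at most $m$ as $T$, and the finitely many $T^s$ are predense below it.

Throughout, θ is a sufficiently large regular cardinal.

**Lemma 3 (Fusion).** *Let $M\prec H(\theta)$ be countable with $W\in M$. Put $Q^M=Q(W)\cap M$ and let $T\in Q^M$. Given sets $A^n_i\subseteq Q^M$ for $n,i<\omega$, put*
$$R^n(S)=\{i:S\text{ has an extension in }A^n_i\}\qquad(S\in Q^M).$$
*Suppose that one of the following holds.*

* *(a) All the sets $R^n(S)$ belong to a selective filter $\mathcal F$, and $W$ is far from $\mathcal F$.*
* *(b) All the sets $R^n(S)$ equal ω.*

*Then there are $T^*\le T$ and $Z=\{i_0<i_1<\cdots\}$ such that, for every $l$, a finite subset of $A^l_{i_l}$ is predense below $T^*$. In case (a) we can take $Z\in\mathcal F$.*

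Neither $\mathcal F$ nor the sets $A^n_i$ are required to belong to $M$.

*Proof.* Enumerate $Q^M=\{S_e:e<\omega\}$ with $S_0=T$. Let $R(e,m,n)$ be the intersection of the sets $R^n((S_e)_s)$ over all $s\in S_e$ of length $m$. For $i\in R(e,m,n)$, extend each of these trees $(S_e)_s$ to a member of $A^n_i$ and take the union. This gives a condition $S_{a(e,m,n,i)}\le S_e$ in $Q^M$. It has the same nodes of length at most $m$ as $S_e$, and a finite subset of $A_i^n$ is predense below it.

Choose $Z'\subseteq R(0,0,0)$ almost contained in every $R(e,m,n)$, with $Z'\in\mathcal F$ in case (a) and $Z'=\omega$ in case (b). Choose $B'\in W$ almost contained in every $L_k(S_e)$. Take a control function $\varphi$ such that, whenever $e,m,n,i,k\le c$,
$$a(e,m,n,i)\le\varphi(c)\ \text{ if defined},\qquad Z'\setminus\varphi(c)\subseteq R(e,m,n),\qquad B'\setminus\varphi(c)\subseteq L_k(S_e).$$

Put $\psi=\varphi\circ\varphi$. There is an infinite $\psi$-sparse set $Z=\{i_0<i_1<\cdots\}\subseteq Z'$ with $[Z]_\psi\notin W$. In case (a), the hypothesis gives such a set in $\mathcal F$. In case (b), split an infinite $\psi\circ\psi$-sparse set into two infinite parts and use (†). Let $B=B'\setminus[Z]_\psi\in W$. Then:

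(‡) If $c<c'$ are in $B\cup Z$ and at least one of them is in $Z$, then $\psi(c)<c'$.

Define $m_0=e_0=0$ and
$$m_{l+1}=1+\max\big((B\cup Z)\cap i_{l+1}\big),\qquad e_{l+1}=a(e_l,m_l,l,i_l).$$
We check by induction that $e_l,m_l,l\le i_l$ and $i_l\in R(e_l,m_l,l)$, so that the definition makes sense. This is clear for $l=0$. Suppose it holds for $l$, and put $c=m_{l+1}-1\ge i_l$. Then $e_{l+1}$, $m_{l+1}$ and $l+1$ are at most $\varphi(c)$, while $i_{l+1}>\varphi(\varphi(c))$ by (‡). The assertion for $l+1$ follows.

Let $T^*=\bigcap_lS_{e_l}$. The numbers $m_l$ strictly increase, and $T^*$ has the same nodes of length at most $m_l$ as $S_{e_l}$. So $T^*$ is a tree. It remains to check that it is a condition.

Suppose that $b\in B$, $i_l<b<i_{l+1}$ and $k\le l$. We have $e_{l+1},k\le\varphi(i_l)$ and $b>\varphi(\varphi(i_l))$, so $b\in L_k(S_{e_{l+1}})$. Since $b<m_{l+1}$, also $b\in L_k(T^*)$. Hence $B\setminus i_k\subseteq L_k(T^*)$ for all $k$. ∎

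Apply case (b) with $A^n_i=D_n\cap M$, where $(D_n)_n$ lists the dense open sets in $M$. It follows that **$Q(W)$ is proper and bounding**.

**Lemma 4.** *Let $x$ be the branch added by $Q(W)$ over $V$. If $V'\supseteq V[x]$ is a bounding extension of $V$, then no P-point of $V'$ contains $W$.*

*Proof.* Suppose that $W'\supseteq W$ is a P-point of $V'$. For some $c<2$, infinitely many of the sets $X_j=\{i>j:x(i)(j)=c\}$ belong to $W'$. By bounding, there is an increasing sequence $(k_n)_n\in V$ such that
$$Y_n=\bigcup_{k_n\le j<k_{n+1}}X_j\in W'\quad\text{for all }n.$$
Since $W'$ is a P-point, another use of bounding gives $h\in V$ with $Y=\bigcap_n(Y_n\cup h(n))\in W'$. The set $Y$ is defined from $x$ and parameters in $V$. We show that densely many conditions force it to be disjoint from a member of $W$, which is a contradiction.

Given $T$, choose $B\in W$ almost contained in every $L_k(T)$. For $i\in B$, let $n(i)$ be the largest $n\le i$ such that $h(n)\le i$ and $i\in L_{k_{n+1}}(T)$. After removing finitely many points from $B$, this is always defined, and $n(i)\to\infty$.

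Let $T'$ consist of those $s\in T$ such that, for every $i\in B\cap|s|$, the sequence $s(i)$ has constant value $1-c$ on $[k_{n(i)},k_{n(i)+1})$. Then $T'$ is a tree, and each $i\in B$ belongs to $L_{k_{n(i)}}(T')$. So $T'\in Q(W)$. It forces $i\notin Y_{n(i)}\cup h(n(i))$ for all $i\in B$, and hence $Y\cap B=\emptyset$. ∎

**The iteration.** Let $\langle P_\alpha,Q(\dot W_\alpha):\alpha<\omega_2\rangle$ be a countable support iteration, with limit $P=P_{\omega_2}$, where each $\dot W_\alpha$ names a P-point. Conditions are functions with countable domain, and omitted coordinates are trivial. Thus $P_\alpha\subseteq P_\beta$ for $\alpha<\beta$. We use the following standard facts [1, 13].

* Each $P_\alpha$ is proper and bounding. Under CH, $P$ is ℵ₂-c.c. and forces 𝔠 ≤ ℵ₂, and CH holds at every stage $\alpha<\omega_2$. No real first appears at a stage of uncountable cofinality.
* *Extension lemma.* Let $N\prec H(\theta)$ be countable and contain the iteration and $\alpha<\beta$. Suppose that $q$ is $(N,P_\alpha)$-generic and forces that $\dot m\in P_\beta\cap N$ and $\dot m\restriction\alpha\in\dot G_\alpha$. Then some $(N,P_\beta)$-generic $q'$ with $q'\restriction\alpha=q$ forces $\dot m\in\dot G_\beta$.
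* If $\operatorname{dom}r\subseteq\sup_n\beta_n$ and every $r\restriction\beta_n$ is in the generic filter, then so is $r$.

We choose the $\dot W_\alpha$ by the usual bookkeeping. The diamond sequence guesses initial parts of names for subsets of $\mathcal P(\omega)$. If the guess at $\alpha$ evaluates to a P-point of $V[G_\alpha]$, we let this be $W_\alpha$. Otherwise $W_\alpha$ is any P-point, which exists by CH.

Suppose that $W'$ is a P-point of $V[G]$. By the chain condition, there is a ground model club such that, at each of its points $\alpha$ of cofinality $\omega_1$, the initial part of the name for $W'$ evaluates to $W'\cap V[G_\alpha]$, and this is a P-point of $V[G_\alpha]$. So $W_\alpha\subseteq W'$ for some $\alpha$. This contradicts Lemma 4 applied over $V[G_\alpha]$.

Thus $V[G]$ has no P-points. In particular CH fails there, and part (1) of the Main Theorem holds.

## 4. A preservation theorem

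A *model* is a countable $N\prec H(\theta)$ containing the iteration. Fix one, and put
$$J=N\cap(\omega_2+1),\qquad P^N_\alpha=P_\alpha\cap N\ \ (\alpha\in J),\qquad P^N=P\cap N.$$
By elementarity, compatibility in $P^N_\alpha$ agrees with compatibility in $P_\alpha$.

An *$\alpha$-sequence* is a sequence $A=(A_i)_{i<\omega}$ of open (that is, downward closed) subsets of $P^N_\alpha$. It need not belong to $N$. For a filter $G$, put
$$A[G]=\{i:G\cap A_i\ne\emptyset\}.$$

Let $\alpha<\beta$ be in $J$, let $A$ be a $\beta$-sequence, and let $r\in P^N_\beta$. Define the $\alpha$-sequence $A^{r,\alpha}$ by
$$A^{r,\alpha}_i=\{s\in P^N_\alpha:\ s\perp r\restriction\alpha,\ \text{ or }\ s\le r'\restriction\alpha\text{ for some }r'\in A_i\text{ with }r'\le r\}.$$
If $G_\alpha$ is generic and $r\restriction\alpha\in G_\alpha$, then
$$A^{r,\alpha}[G_\alpha]=\{i:\exists r'\in A_i\ (r'\le r\text{ and }r'\restriction\alpha\in G_\alpha)\}.\tag{4.1}$$

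A **system** for $N$ is a family $\mathcal S=(\mathcal S_\alpha)_{\alpha\in J}$, where $\mathcal S_\alpha$ is a set of $\alpha$-sequences, such that:

* **(S1)** Each $\mathcal S_\alpha$ is closed under finite coordinatewise intersections.
* **(S2)** If $D\in N$ is dense open in $P_\alpha$, then the constant sequence with value $D\cap N$ is in $\mathcal S_\alpha$.
* **(S3)** If $\alpha<\beta$, $A\in\mathcal S_\beta$ and $r\in P^N_\beta$, then $A^{r,\alpha}\in\mathcal S_\alpha$.

The system is *countable* if every $\mathcal S_\alpha$ is countable. Its *base* is the family $\{A[P_0]:A\in\mathcal S_0\}$ of subsets of ω, where $P_0$ is the trivial forcing.

In the next lemma, the countable poset $P^N$ is treated as a forcing over $V$ in its own right, with generic filter $\dot g$.

**Lemma 5.** *Let $u_t$, for $t\in I$, be ultrafilters. There are $P^N$-names $\dot u_t$ for ultrafilters extending $u_t$ with the following property. Suppose that $\mathcal A$ is a countable set of $\omega_2$-sequences, and that $P^N$ forces $A[\dot g]\in\dot u_t$ for all $A\in\mathcal A$ and $t\in I$. Then there is a countable system $\mathcal S$ with $\mathcal A\subseteq\mathcal S_{\omega_2}$ whose base is contained in $\bigcap_tu_t$.*

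*Proof.* Let $\alpha<\beta$ be in $J$. If $r\in P^N_\beta$ and $s\in P^N_\alpha$ extends $r\restriction\alpha$, then $s\cup r\restriction[\alpha,\beta)$ is a common extension of $s$ and $r$ in $N$. So $P^N_\alpha$ is a complete suborder of $P^N_\beta$, with restriction as the projection.

By recursion on $\beta\in J$, choose $P^N_\beta$-names $\dot u^\beta_t$ for ultrafilters, so that $\dot u_t^0$ names $u_t$ and $\dot u^\beta_t$ extends the union of the earlier ones. Put $\dot u_t=\dot u_t^{\omega_2}$. Let $\mathcal S^+_\beta$ consist of all $\beta$-sequences $A$ such that $P^N_\beta$ forces $A[\dot g_\beta]\in\dot u^\beta_t$ for every $t$. Conditions (S1) and (S2) clearly hold.

For (S3), let $A\in\mathcal S^+_\beta$ and $r\in P^N_\beta$, and let $g_\alpha$ be $P^N_\alpha$-generic. If $r\restriction\alpha\notin g_\alpha$, then $A^{r,\alpha}[g_\alpha]=\omega$. Otherwise, extend $g_\alpha$ to a $P^N_\beta$-generic $g_\beta$ containing $r$. Then $A[g_\beta]\subseteq A^{r,\alpha}[g_\alpha]$. So the latter set belongs to $u^\beta_t\cap V[g_\alpha]=u^\alpha_t$.

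Thus $\mathcal S^+$ is a system whose base lies in $\bigcap_tu_t$. Let $\mathcal S$ be the closure of $\mathcal A$ under (S1)–(S3). ∎

**Theorem 6.** *Let $\mathcal S$ be a countable system for $N$, and let $\mathcal F$ be a selective filter containing its base. Suppose that for every $\alpha\in N\cap\omega_2$, every $(N,P_\alpha)$-generic condition forces that $\dot W_\alpha$ is far from $\mathcal F$. Then every $p\in P^N$ has an $(N,P)$-generic extension forcing that $A[\dot G]\in\mathcal F$ for all $A\in\mathcal S_{\omega_2}$.*

*Proof.* Call $q\in P_\beta$ *$\beta$-good* if it forces $A[\dot G_\beta]\in\mathcal F$ for all $A\in\mathcal S_\beta$. By (S2), such a condition is $(N,P_\beta)$-generic. The trivial condition is 0-good. So it suffices to prove the following by induction on $\beta\in J$.

> $(*)_\beta$ If $\alpha\in J\cap\beta$, $q$ is $\alpha$-good, $r\in P^N_\beta$ and $q\le r\restriction\alpha$, then $q$ and $r$ have a $\beta$-good common extension.

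Fix $\beta,\alpha,q,r$. By (S1), we can choose a coordinatewise decreasing sequence $A^0,A^1,\ldots$ in $\mathcal S_\beta$ such that every member of $\mathcal S_\beta$ contains some $A^n$ coordinatewise. It is enough to force all the sets $A^n[\dot G_\beta]$ into $\mathcal F$.

**Successor case: $\beta=\eta+1$.** Take an $\eta$-good $q'$ below $q$ and $r\restriction\eta$, using $(*)_\eta$ if $\alpha<\eta$. Work in $V[G_\eta]$, where $q'\in G_\eta$. Put $M=N[G_\eta]$ and
$$\bar A^n_i=\{s(\eta)[G_\eta]:s\in A^n_i,\ s\restriction\eta\in G_\eta\}.$$

Every $S\in Q(W_\eta)\cap M$ equals $s(\eta)[G_\eta]$ for some $s\in P^N_\beta$ with domain $\{\eta\}$. By (4.1), $S$ has an extension in $\bar A^n_i$ for every $i\in(A^n)^{s,\eta}[G_\eta]$. This set is in $\mathcal F$, by (S3) and the goodness of $q'$. Also, $W_\eta$ is far from $\mathcal F$.

Lemma 3(a) now gives $T^*\le r(\eta)[G_\eta]$ and $Z=\{i_0<i_1<\cdots\}\in\mathcal F$ such that $T^*$ forces $i_l\in A^l[\dot G_\beta]$ for all $l$. So it forces $Z\subseteq^*A^n[\dot G_\beta]$ for all $n$. The condition $q'^\frown\dot T^*$ is as required.

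**Limit case.** Let $\gamma\in J\cap\beta$ and let $G_\gamma$ be generic. Write
$$P^N_\beta/G_\gamma=\{s\in P^N_\beta:s\restriction\gamma\in G_\gamma\}.$$
Say that $s$ *admits $(Z,n)$ over $G_\gamma$* if $s\in P^N_\beta/G_\gamma$ and, for every $k$, some extension of $s$ in $P^N_\beta/G_\gamma$ belongs to $A^n_i$ for all $i\in Z\cap k$.

*Claim. If $G_\gamma$ contains a $\gamma$-good condition, then for every $s\in P^N_\beta/G_\gamma$ and every $n$ there is $Z\in\mathcal F\cap V$ such that $s$ admits $(Z,n)$ over $G_\gamma$.*

To prove this, enumerate $P^N_\beta/G_\gamma=\{s_e:e<\omega\}$ with $s_0=s$. By (4.1) and (S3), the set $R_e$ of those $i$ for which $s_e$ has an extension $s_{a(e,i)}\in A^n_i$ belongs to $\mathcal F$. Take $Z'\subseteq R_0$ in $\mathcal F$ almost contained in every $R_e$. Take a control function $\varphi$ such that, for $e,i\le c$, we have $Z'\setminus\varphi(c)\subseteq R_e$, and $a(e,i)\le\varphi(c)$ when it is defined.

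Let $Z=\{i_0<i_1<\cdots\}\subseteq Z'$ be a $\varphi\circ\varphi$-sparse member of $\mathcal F\cap V$. Put $e_0=0$ and $e_{l+1}=a(e_l,i_l)$. By induction, $e_l\le i_l$ and $i_l\in R_{e_l}$, so the recursion never stops. The decreasing sequence $(s_{e_l})_l$ proves the Claim.

Now choose $\alpha=\beta_0<\beta_1<\cdots$ in $J$, cofinal in $N\cap\beta$. Take a model $N^+$ containing $N$, $\mathcal S$, $\mathcal F$, $q$, $(A^n)_n$ and $(\beta_n)_n$. Choose $Y\in\mathcal F$ almost contained in every member of $\mathcal F\cap N^+$.

We construct $\beta_n$-good, $(N^+,P_{\beta_n})$-generic conditions $q_n$, with $q_0\le q$ and $q_{n+1}\restriction\beta_n=q_n$. We also construct $P_{\beta_n}$-names for objects $r_n,Z_n,k_n$, with $r_0=r$, such that:

* (i) $q_n$ forces that $Z_n\in\mathcal F\cap N^+$, that $r_n$ admits $(Z_n,n)$ over $G_{\beta_n}$, and that $Y\setminus k_n\subseteq Z_n$.
* (ii) $q_{n+1}$ forces that $r_{n+1}\le r_n$, that $k_{n+1}>k_n$, and that $r_{n+1}\in A^n_i$ for all $i\in Z_n\cap k_{n+1}$.

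Let $q_0\le q$ be any $(N^+,P_\alpha)$-generic condition. The Claim and elementarity give a suitable $Z_0$ in $N^+[G_\alpha]\cap V=N^+$. Then $k_0$ exists by the choice of $Y$.

Given stage $n$, work in $V[G_{\beta_n}]$ with $q_n\in G_{\beta_n}$. For each $k$, use (i) to choose $r^k\le r_n$ in $P^N_\beta/G_{\beta_n}$ that belongs to $A^n_i$ for all $i\in Z_n\cap k$. Then choose $Z^k\in\mathcal F\cap V$ and a $\beta_{n+1}$-good condition $m^k\le r^k\restriction\beta_{n+1}$ such that $m^k\restriction\beta_n\in G_{\beta_n}$ and
$$m^k\Vdash\text{“}r^k\text{ admits }(Z^k,n+1)\text{ over }\dot G_{\beta_{n+1}}\text{”}.$$
This is possible by genericity. Indeed, by $(*)_{\beta_{n+1}}$ and the Claim, the restrictions to $\beta_n$ of such conditions are dense below any common extension of $q_n$ and $r^k\restriction\beta_n$.

By elementarity, we may take the sequence $(r^k,m^k,Z^k)_k$ in $N^+[G_{\beta_n}]$. Each of its terms then belongs to $N^+$. By Lemma 1 and elementarity, there is $Z\in\mathcal F\cap N^+$ with $Z\setminus k\subseteq Z^k$ for infinitely many $k$. Since $Y\subseteq^*Z$, there is $k>k_n$ with $Y\setminus k\subseteq Z^k$. For this $k$ put
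$$k_{n+1}=k,\qquad r_{n+1}=r^k,\qquad Z_{n+1}=Z^k.$$
Back in $V$, apply the extension lemma for $N^+$ to $q_n$ and a name for $m^k$. This gives $q_{n+1}$. It forces a $\beta_{n+1}$-good condition into the generic filter, so it is itself $\beta_{n+1}$-good. Conditions (i) and (ii) hold by construction.

Let $q^*=\bigcup_nq_n$, and let $G_\beta$ be generic with $q^*\in G_\beta$. For $l\ge n$ we have $r_l\le r_n$ and $r_l\restriction\beta_l\in G_\beta$, so $r_n\restriction\beta_l\in G_\beta$. Since $\operatorname{dom}r_n\subseteq N\cap\beta$, it follows that $r_n\in G_\beta$. By (i) and (ii),
$$Y\cap[k_l,k_{l+1})\subseteq A^l[G_\beta]\subseteq A^n[G_\beta]\qquad(l\ge n).$$
Thus $Y\setminus k_n\subseteq A^n[G_\beta]$ for every $n$. So $q^*$ is $\beta$-good. It extends $q$ and forces $r\in\dot G_\beta$, and any common extension of $q^*$ and $r$ witnesses $(*)_\beta$. ∎

## 5. The ultrafilter

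We work in $V$. The iteration $P$ has already been fixed.

### 5.1. Trees and indices

For each $0<\delta<\omega_1$, choose ordinals $\delta_i<\delta$, for $i<\omega$, such that every $\beta<\delta$ satisfies $\beta\le\delta_i$ for all but finitely many $i$. Define well-founded trees $\Gamma_\delta\subseteq\omega^{<\omega}$ by
$$\Gamma_0=\{\emptyset\}\cup\{\langle i\rangle:i<\omega\},\qquad\Gamma_\delta=\{\emptyset\}\cup\{\langle i\rangle^\frown t:i<\omega,\ t\in\Gamma_{\delta_i}\}.$$
Every node $t$ is either a leaf or an *inner* node, which has all the successors $t^\frown i$. Let $I_\delta$ be the set of inner nodes of $\Gamma_\delta$. Write $\ell(t)$ for the last entry of a nonempty node $t$.

An *index* is a pair $(\delta,t)$ with $t\in I_\delta$. For $\delta>0$, declare that the *parent* of $(\delta,\emptyset)$ is $(0,\emptyset)$, and that the parent of $(\delta,\langle i\rangle^\frown t)$ is $(\delta_i,t)$.

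Passing to a parent lowers the first coordinate. So the indices form a tree with root $(0,\emptyset)$ in which every element has finitely many ancestors. In particular, **every chain of indices is countable**, and distinct indices with the same first coordinate are incomparable.

We will attach a positive set $C_x$ to each index $x$, beginning with $C_{(0,\emptyset)}=\omega$. Whenever $C_x$ has been chosen, we use Lemma 2 to allot pairwise almost disjoint positive sets $C'_y\subseteq C_x$ to the children $y$ of $x$. Later we choose $C_y\subseteq C'_y$. This guarantees:

* **(C1)** If $y$ is a child of $x$, then $C_y\subseteq C_x$. If $x,y$ are incomparable, then $C_x\cap C_y$ is finite.

At stage $\delta>0$, the sets $C'_{(\delta,t)}$ for $t\in I_\delta$ have already been allotted, and they are pairwise almost disjoint. We remove finitely many points from each to make them pairwise disjoint and to put $C'_{(\delta,t)}$ above $\ell(t)$. This guarantees:

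* **(C2)** For fixed $\delta$, the sets $C_{(\delta,t)}$ are pairwise disjoint, and $\min C_{(\delta,t)}>\ell(t)$ for $t\ne\emptyset$.

When $\delta$ is understood, we write $C_t$ and $C'_t$.

### 5.2. The choice at stage δ

A *task* is a pair $(N,\dot f)$, where $N$ is a model and $\dot f\in N$ is a $P$-name for a function from ω to $2^\omega$. An *isomorphism* of tasks is an ∈-isomorphism of the models that sends the iteration to itself and the first name to the second. By CH, there are at most ℵ₁ isomorphism types. Choose tasks $(N_\delta,\dot f_\delta)$, for $0<\delta<\omega_1$, so that every type occurs unboundedly often.

At stage $\delta$, write $(N,\dot f)$ for $(N_\delta,\dot f_\delta)$. For each $t\in I_\delta$ choose an ultrafilter $u_t\supseteq\mathcal H\cup\{C'_t\}$. Let $\dot u_t$ be the $P^N$-names given by Lemma 5.

A $P^N$-generic filter $g$ determines a function $f_g:\omega\to2^\omega$, where $f_g(k)(j)=c$ if and only if some $r\in g$ forces, in $P$, that $\dot f(k)(j)=c$. In $V[g]$, define $v:\Gamma_\delta\to2^\omega$ and $K\subseteq\Gamma_\delta$ by recursion from the leaves.

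* If $t$ is a leaf, put $v(t)=f_g(\ell(t))$ and $t\in K$.
* If $t$ is inner, let $v(t)$ be the limit of the sequence $(v(t^\frown i))_i$ along $\dot u_t[g]$. Put $t\in K$ if and only if the set
$$B_t=\{i:t^\frown i\in K\text{ and }v(t^\frown i)=v(t)\}$$
belongs to $\dot u_t[g]$.

The set $K$ is needed only for discreteness. For $j<\omega$ put
$$X_j=\bigcup_{t\in I_\delta}\big\{i\in C'_t:\ v(t^\frown i)\restriction j=v(t)\restriction j,\text{ and }(i\in B_t\Leftrightarrow t\in K)\big\}.$$
Each $X_j$ belongs to every $\dot u_t[g]$. Define $\omega_2$-sequences $A^j$ by $A^j_i=\{r\in P^N:r\Vdash_{P^N}i\in\dot X_j\}$, so that $A^j[g]=X_j$.

Take a countable $M_\delta\prec H(\theta)$ containing all these objects and names. By the forcing theorem and absoluteness, any filter $g\subseteq P^N$ that is generic over $M_\delta$ evaluates the names for $v$ and $K$ to objects with the following properties.

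* **(V1)** If $t$ is a leaf, then $v(t)=f_g(\ell(t))$ and $t\in K$.
* **(V2)** If $i\in C'_t\cap A^j[g]$, then $v(t^\frown i)\restriction j=v(t)\restriction j$, and
$$t\in K\iff\big(t^\frown i\in K\text{ and }v(t^\frown i)=v(t)\big).$$

Apply Lemma 5 to the sequences $A^j$ together with the constant sequences whose value is a dense open subset of $P^N$ lying in $M_\delta$. We obtain a countable system $\mathcal S^\delta$ for $N_\delta$ whose base lies in every $u_t$.

All members of $u_t$ are positive. By Lemma 2, choose a positive set $C_t\subseteq C'_t$ that is almost contained in every member of this base. This completes stage $\delta$.

### 5.3. Two filters for each δ

Let $\mathcal E_\delta$ be the filter generated by the sets
$$Z(H,h)=\bigcup_{t\in I_\delta}\big((H\cap C_t)\setminus h(t)\big),\qquad H\in\mathcal H,\quad h:I_\delta\to\omega.$$
It is proper and contains $\mathcal H$. For $\delta>0$ it also contains the base of $\mathcal S^\delta$.

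The filter $\mathcal E_\delta$ is selective. It has sparse sets because $\mathcal H$ does. Given pairs $(H_n,h_n)$, take $H\in\mathcal H$ almost contained in all the $H_n$. Enumerate $I_\delta$ as $t_0,t_1,\ldots$, and choose $h(t_j)$ so large that $h(t_j)\ge h_n(t_j)$ and $H\setminus h(t_j)\subseteq H_n$ for all $n\le j$. Then $Z(H,h)\subseteq^*Z(H_n,h_n)$ for all $n$.

Next define proper filters $\mathcal U_{\delta,t}$, for $t\in\Gamma_\delta$, by recursion from the leaves. For a leaf $t$, let $\mathcal U_{\delta,t}=\{Y:\ell(t)\in Y\}$. For an inner node $t$, let
$$Y\in\mathcal U_{\delta,t}\iff\{i\in C_t:Y\notin\mathcal U_{\delta,t^\frown i}\}\text{ is null}.$$
Put $\mathcal U_\delta=\mathcal U_{\delta,\emptyset}$. Note that $\mathcal U_0=\mathcal H$.

The filters $\mathcal U_\delta$ increase with $\delta$. To see this, observe that (C1) and induction from the leaves give $\mathcal U_{\delta,\langle i\rangle^\frown t}\supseteq\mathcal U_{\delta_i,t}$. Now let $\beta<\delta$. By induction on $\delta$, we have $\mathcal U_{\delta,\langle i\rangle}\supseteq\mathcal U_{\delta_i}\supseteq\mathcal U_\beta$ for all but finitely many $i$. Finite sets are null, so $\mathcal U_\delta\supseteq\mathcal U_\beta$.

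Define
$$\mathcal U=\bigcup_{\delta<\omega_1}\mathcal U_\delta.$$
This is a proper filter containing the cofinite sets.

For $Z\in\mathcal E_\delta$, let $\Gamma_\delta(Z)$ be the subtree of $\Gamma_\delta$ obtained by starting at $\emptyset$ and keeping, at each inner node $t$, the successors $t^\frown i$ with $i\in Z\cap C_t$. Every set $C_t\setminus Z$ is null. So induction from the leaves gives
$$Y_\delta(Z):=\{\ell(t):t\text{ is a leaf of }\Gamma_\delta(Z)\}\in\mathcal U.\tag{5.1}$$

**Lemma 7.** *In any proper bounding extension of $V$, every P-point $W$ is far from $\mathcal E_\delta$ for all but countably many $\delta$.*

*Proof.* Call an index $x$ *near* if there is a control function $\varphi$ such that $[H\cap C_x]_\varphi\in W$ for all $H\in\mathcal H$.

Suppose that two incomparable indices $x,y$ are near. We may use the same $\varphi$ for both. By (C1), some $\varphi\circ\varphi$-sparse $H\in\mathcal H$ is disjoint from $C_x\cap C_y$. By (†), the sets $[H\cap C_x]_\varphi$ and $[H\cap C_y]_\varphi$ are disjoint members of $W$, which is impossible. So the near indices form a chain, and there are only countably many of them.

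Fix $\delta$ such that no index $(\delta,t)$ is near, and fix $\varphi$. For each $t\in I_\delta$, choose $H_t\in\mathcal H$ with $[H_t\cap C_t]_\varphi\notin W$. Let $H\in\mathcal H\cap V$ be almost contained in every $H_t$. Then $[H\cap C_t]_\varphi\notin W$ for every $t$.

Since $W$ is a P-point, some $B\in W$ has finite intersection with each of these sets. So for each $t$, only finitely many members of $H\cap C_t$ are $\varphi$-close to a member of $B$. By bounding, there is $h\in V$ such that these members are all below $h(t)$. Then $[Z(H,h)]_\varphi\cap B=\emptyset$. Hence $W$ is far from $\mathcal E_\delta$. ∎

## 6. Proof of the Main Theorem

Part (1) was proved in §3. For parts (2) and (3), let $p\in P$, and let $\dot f$ name a function from ω to $2^\omega$. Choose a model $N$ containing $p$, $\dot f$ and the sequence $(\mathcal E_\delta)_{\delta<\omega_1}$. Choose $\delta\ge N\cap\omega_1$ for which there is an isomorphism
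$$\sigma:(N_\delta,\dot f_\delta)\to(N,\dot f).$$

The map $\sigma$ preserves the order on conditions, restrictions, and dense open sets belonging to the models. Taking pointwise images therefore turns $\mathcal S^\delta$ into a countable system for $N$ with the same base. That base is contained in $\mathcal E_\delta$.

Let $\alpha\in N\cap\omega_2$, and suppose that $G_\alpha$ contains an $(N,P_\alpha)$-generic condition. By Lemma 7, the set
$$\{\xi<\omega_1:W_\alpha\text{ is not far from }\mathcal E_\xi\}$$
is countable. It belongs to $N[G_\alpha]$, so it is contained in $N[G_\alpha]\cap\omega_1=N\cap\omega_1$. Hence $W_\alpha$ is far from $\mathcal E_\delta$.

Theorem 6 thus applies with $\mathcal F=\mathcal E_\delta$. Let $q\le p$ be the resulting condition, and let $G$ be generic with $q\in G$. Put $f=\dot f[G]$ and $g=\sigma^{-1}[G\cap N]$.

Since $q$ is $(N,P)$-generic, $g$ is a filter on $P^{N_\delta}$. Moreover, $A[g]\in\mathcal E_\delta$ for every $A\in\mathcal S^\delta_{\omega_2}$. Applied to the constant sequences, this shows that $g$ is generic over $M_\delta$. Also $f_g=f$, because $\sigma$ preserves the forcing relation for statements about the values of the name.

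We therefore have $v$ and $K$ satisfying (V1) and (V2), and every $A^j[g]$ belongs to $\mathcal E_\delta$. By selectivity, choose $Z\in\mathcal E_\delta\cap V$ with
$$Z\subseteq A^1[g]\cap\bigcup_tC_t\qquad\text{and}\qquad Z\subseteq^*A^j[g]\ \text{ for all }j.$$

**Proof of (2).** By (V2), the bit $v(t)(0)$ does not change along any edge of $\Gamma_\delta(Z)$. By (V1), the function $k\mapsto f(k)(0)$ is constant on $Y_\delta(Z)$, and this set belongs to $\mathcal U$ by (5.1).

Every subset of ω has the form $\{k:f(k)(0)=1\}$ for some $f$. Since $p$ and $\dot f$ were arbitrary, $P$ forces that every subset of ω contains or is disjoint from a member of $\mathcal U$. So $\mathcal U$ is an ultrafilter in $V$ and generates one in $V[G]$. By CH in $V$, it has size ℵ₁. Bounding gives 𝔡 = ℵ₁.

**Proof of (3).** Let $d$ be the usual metric on $2^\omega$. By (C2), each $i\in Z$ lies in a unique $C_t$. For this $t$, put
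$$y_i=v(t^\frown i),\qquad\varepsilon_i=d\big(v(t),v(t^\frown i)\big).$$
By (V2), $\varepsilon_i\to0$ along $Z$. Let $\rho_i$ be the least nonzero distance in the finite set $\{v(\emptyset)\}\cup\{y_{i'}:i'\in Z,\ i'\le i\}$, or 1 if there is none. By selectivity, we can shrink $Z$ within $\mathcal E_\delta\cap V$ so that
$$\varepsilon_{i'}<\rho_i\quad\text{whenever }i<i'\text{ are in }Z.\tag{6.1}$$
Write $\Gamma=\Gamma_\delta(Z)$ and $Y=Y_\delta(Z)\in\mathcal U$.

The *cone* of a node is the set of its extensions in $\Gamma$, including itself. Give $\Gamma$ the topology generated by the cones and their complements. This space is compact. Indeed, identify each node with its set of initial segments. Since $\Gamma$ is well-founded, this identifies $\Gamma$ with the set of all nonempty downward closed chains, which is closed in $2^\Gamma$.

For each $j$, the function $t\mapsto v(t)\restriction j$ changes along only finitely many edges of $\Gamma$. Its fibres are therefore finite Boolean combinations of cones, and so $v$ is continuous on $\Gamma$. Hence $v[\Gamma]$ is a countable compact set containing $f[Y]$.

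It remains to show that every point of $f[Y]$ is isolated in $v[\Gamma]$. List the nodes of $\Gamma$ in order of their last entries, with $\emptyset$ first. By (C2), distinct nodes have distinct last entries, and each nonempty node comes after its immediate predecessor in $\Gamma$.

By (6.1), if the value of a node differs from that of its immediate predecessor, then it differs from the values of all earlier nodes. Consequently, if $s$ is the first node with value $y$, then every node with value $y$ extends $s$, and $v$ is constant along the path between them.

Now let $y\in f[Y]$, and let $s$ be the first node with value $y$. Some leaf has value $y$, and that leaf is in $K$. Applying (V2) along the path from this leaf down to $s$ gives $s\in K$. Applying (V2) upwards from $s$ then shows that every node in the cone of $s$ lies in $K$ and has value $y$.

So the nodes of $\Gamma$ with value $y$ are exactly those in the cone of $s$. The complement of this cone is compact, and its image is $v[\Gamma]\setminus\{y\}$. Thus $y$ is isolated in $v[\Gamma]$, and $f[Y]$ is discrete. Since $p$ and $\dot f$ were arbitrary, the Main Theorem follows. ∎

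**A remaining question.** Our ultrafilter is non-top because it is Tukey below $[\omega_1]^{<\omega}$ while 𝔠 = ℵ₂. The proof does not decide whether the existence of an ultrafilter that is not Tukey *above* $[\omega_1]^{<\omega}$ implies the existence of a P-point.
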